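\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{dfn}[thrm]{Definition}
\newtheorem{rmrk}[thrm]{Remark}
\newtheorem*{hyp}{HYPOTHESIS}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\La}{\mathcal L}
\newcommand{\Ba}{\mathcal B_\gamma}
\newcommand{\BB}{\mathbb B}
\newcommand{\ve}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Unique continuation for variable coefficient Baouendi--Grushin operators]{Strong unique continuation for variable coefficient Baouendi--Grushin operators with singular lower order terms, and its failure at the Jerison--Kenig endpoint}
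\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=(\nabla_z,|z|^\gamma\nabla_t)$ on $\R^m\times\R^k$ and $Q=m+(\gamma+1)k$. For every $\gamma>0$ and in all dimensions, we prove quantitative strong unique continuation at a degenerate point for the inequality $|X_i(a_{ij}X_ju)|\le V|u|+W|Xu|$, with $V\in L^p$, $p>Q/2$, and $W\in L^q$, $q>Q$. The coefficients are the identity at the point and block diagonal on the degeneracy manifold. They are Lipschitz along the vector fields, and may even be only H\"older continuous at that manifold. The proof rests on a pointwise Carleman estimate and uses no special functions. We also show that, in contrast with the theorem of Jerison and Kenig, the endpoint cannot be included in general: for almost every $\gamma$ and all $m\ge11$, $k\ge2$, the Baouendi--Grushin equation with a suitable complex potential in $L^{Q/2}$ has a nontrivial solution with a zero of infinite order.
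\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study unique continuation for the degenerate elliptic operators
\begin{equation}\label{op}
\La=\sum_{i,j=1}^NX_i\big(a_{ij}(z,t)X_j\big),\qquad X=(X_1,\dots,X_N)=(\nabla_z,|z|^\gamma\nabla_t),
\end{equation}
where $(z,t)\in\R^m\times\R^k$, $m,k\ge1$, $N=m+k$ and $\gamma>0$. The assumptions on the matrix $A=[a_{ij}]$ are listed in \eqref{L} below. The choice $A=I$ gives the operator of Baouendi \cite{Ba} and Grushin \cite{Gr},
\[
\Ba=\Delta_z+|z|^{2\gamma}\Delta_t .
\]
Ellipticity is lost on $M=\{z=0\}$, where the role of the dimension is played by $Q=m+(\gamma+1)k$. We ask whether a nontrivial solution of
\begin{equation}\label{eq}
|\La u|\le V|u|+W|Xu|
\end{equation}
can vanish to infinite order at a point of $M$.

For uniformly elliptic operators this question is well understood. Lipschitz leading coefficients suffice \cite{AKS}, and H\"older coefficients do not \cite{Pl}. Jerison and Kenig \cite{JK} proved strong unique continuation for $\Delta-V$ with $V\in L^{N/2}$, $N\ge3$. Wolff \cite{W1} found a way to treat singular drifts, and Koch and Tataru \cite{KT} obtained a theorem that allows at the same time Lipschitz coefficients, $V\in L^{N/2}$ and $W\in L^q$, $q>N$. Nothing similar is true for general subelliptic operators. By a result of Bahouri \cite{Bah}, even weak unique continuation fails for the Heisenberg sub-Laplacian with a smooth potential.

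Strong unique continuation for $\Ba$ was discovered by Garofalo \cite{G} by means of a frequency function. Garofalo and Vassilev \cite{GV} extended it to operators \eqref{op} satisfying a structural condition, called (H) in \cite{BM}. Carleman estimates in $L^2$ were proved by Banerjee, Garofalo and Manna \cite{BGM} for $\Ba$, and by Banerjee and Manna \cite{BM} under (H). In all these works the lower order terms are controlled by an angle function $\psi$ which vanishes on $M$, so that general bounded potentials are excluded. Garofalo and Shen \cite{GS} removed this restriction when $A=I$, $\gamma=k=1$ and $m\ge2$, and allowed $V\in L^p$ for certain finite $p$. The extension of their theorem to the general case is posed as an open problem in \cite{BGM} and \cite{BM}.

There has been progress on this problem. De Bie and Lian \cite{DL} treated $A=I$, $W=0$ and integer $\gamma$ by estimating the projections on Grushin harmonics. Their exponents are in general larger than $Q/2$; for instance they need $p>(\gamma+1)(N-2)+1$ when $m\ge4$ and $k\ge2$. Abatangelo, Ferrero and Luzzini \cite{AFL} considered potentials with Sobolev regularity. Very recently Banerjee and Garofalo \cite{BG} treated operators satisfying (H), with $W=0$ and potentials having a subcritical power singularity at the origin, provided that $m\ge3$ and $\gamma\le1$.

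Theorem \ref{main} below solves the problem for variable coefficients, for all $\gamma$, $m$ and $k$, with $V\in L^p$, $p>Q/2$, and with a drift $W\in L^q$, $q>Q$. Neither threshold can be lowered. Our condition on $A$ is much weaker than (H), and it allows coefficients that are only H\"older continuous at $M$. Theorem \ref{quant} is a quantitative version. One might expect that $p=Q/2$ is admissible too, as it is for the Laplacian. Theorem \ref{counter} shows that this is false for almost every $\gamma$ in high dimensions, already for $A=I$ and $W=0$. Thus $p>Q/2$ is exactly the range in which the theorem holds for the whole family of operators.

Our method differs from those of the papers on $\Ba$ just quoted. We do not try to remove $\psi$ from an integral inequality. We prove instead that $e^\Phi|u|$ obeys a maximum principle, for a weight $\Phi$ that is not a function of the gauge (Theorem \ref{point}). Outside a thin layer around $M$, the weight is convexified in the directions transversal to $M$. This gives enough pseudoconvexity on each Whitney ball to exclude a maximum by elliptic methods. At a maximum inside the layer, the same convexification forces $e^\Phi u$ to be essentially supported in a slab, and a Pohozaev identity in the variable $z$ shows that this is impossible.

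Several ingredients come from earlier work. The elliptic step uses H\"ormander's pseudoconvexity \cite{Ho}, Wolff's lemma \cite{W1}, the restriction method of \cite{KRS}, the localization of \cite{KT}, and norms like those in \cite{HT,Ha}. See also \cite{CET} for a quantitative use of Wolff's lemma. As in Regbaoui \cite{Reg}, we first improve the rate of vanishing and then use a more singular weight. The counterexample follows Meshkov \cite{Me} in passing from one homogeneous solution to the next. The idea of concentrating the coefficient on a thin set appears in \cite{W2,KT2}.

Section \ref{pre} fixes the notation, recalls the tools and states the results, which are proved in Section \ref{mn}. The Appendix contains the proof of a local elliptic Carleman estimate.

\section{Notations and preliminary results}\label{pre}

Put $\beta=\gamma+1$. The dilations $\delta_\lambda(z,t)=(\lambda z,\lambda^\beta t)$ have Jacobian $\lambda^Q$ and generator $Z=z\cdot\nabla_z+\beta t\cdot\nabla_t$. The gauge and the angle function are
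\[
\rho=(|z|^{2\beta}+\beta^2|t|^2)^{\frac1{2\beta}},\qquad \psi=|X\rho|^2=\frac{|z|^{2\gamma}}{\rho^{2\gamma}} .
\]
We write $B_r=\{\rho<r\}$, and $\BB_r$ for the Euclidean ball. The dot product of complex vectors is bilinear. We use the identities of \cite{G},
\begin{equation}\label{id}
Xv\cdot X\rho=\frac\psi\rho Zv,\qquad \Ba f(\rho)=\psi\Big(f''(\rho)+\frac{Q-1}\rho f'(\rho)\Big),
\end{equation}
and the Sobolev inequality (see \cite{FGW})
\begin{equation}\label{sob}
\|v\|_{\frac{2Q}{Q-2}}\le C\|Xv\|_2,\qquad v\in C_0^\infty(\R^N).
\end{equation}
Let $A_{11}$, $A_{12}$, $A_{22}$ be the blocks of $A$ of sizes $m\times m$, $m\times k$, $k\times k$.

\begin{hyp}
The matrix $A$ is real, symmetric, continuous in $B_1$ and locally Lipschitz in $B_1\setminus M$. For some $\Lambda\ge1$ and $0<\kappa\le1$,
\begin{equation}\label{L}\tag{L}
\Lambda^{-1}I\le A\le\Lambda I,\qquad A(0,0)=I,\qquad A_{12}(0,t)=0,\qquad |XA|\le\Lambda|z|^{\kappa-1}.
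\end{equation}
\end{hyp}

Condition (H) of \cite{GV,BM} implies \eqref{L} with $\kappa=1$. In addition it forces $A_{22}=I$ on $M$, and most derivatives $X_la_{ij}$ to vanish there. By integrating in $z$, and in $t$ along a segment at height $|z|=|t-t'|^{1/\beta}$, we obtain from \eqref{L} that, for points of $B_{1/8}$,
\begin{equation}\label{hol}
|A(z,t)-A(0,t')|\le C\big(|z|^\kappa+|t-t'|^{\kappa/\beta}\big),\qquad |A_{12}(z,t)|\le C|z|^\kappa .
\end{equation}

\begin{dfn}
A complex valued function $u$ is a solution of \eqref{eq} if it is locally a limit of smooth functions in the norm $\|u\|_2+\|Xu\|_2$, and the distribution $\La u$ is a function satisfying \eqref{eq} almost everywhere. It vanishes to infinite order at the origin if $\int_{B_r}|u|^2\psi=O(r^j)$ as $r\to0$, for every $j$.
\end{dfn}

After lowering one of the exponents $p,q$, and then $\kappa$, we may assume that
\begin{equation}\label{VW}
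\|V\|_{L^{q/2}(B_1)}+\|W\|_{L^q(B_1)}\le K,\qquad q>Q,\qquad \kappa\le1-Q/q .
\end{equation}
A constant is universal if it depends only on $m,k,\gamma,\Lambda,\kappa,q,K$. The letters $c,C$ denote positive constants which may change from line to line.

If $u$ is a solution, $\chi$ is a Lipschitz cutoff with values in $[0,1]$, and $v=\chi u$, then for every test function $\phi$,
\begin{equation}\label{cut}
\Big|\int AXv\cdot X\bar\phi\Big|\le\int(V|v|+W|Xv|)|\phi|+C\int|X\chi|\big((|Xu|+W|u|)|\phi|+|u||X\phi|\big).
\end{equation}
We also need the standard local estimates in a crude form. Let $u$ be a solution in a bounded open set $\Omega\subset\{|z|\le R\}$, $R\ge1$, with $A$ measurable and elliptic and with the bound \eqref{VW} on $\Omega$. If $\Omega'\subset\Omega$ is at Euclidean distance at least $h\in(0,1]$ from $\partial\Omega$, then
\begin{equation}\label{moser}
\|Xu\|_{L^2(\Omega')}+\|u\|_{L^\infty(\Omega')}\le C(R^\gamma/h)^{Q/2}\|u\|_{L^2(\Omega)} .
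\end{equation}
This is Caccioppoli's inequality and Moser's iteration based on \eqref{sob}, compare \cite{FL}. One uses $V+W^2\in L^{q/2}$ and cutoffs with $|X\chi_j|\le C2^jR^\gamma/h$, and the exponent is $\sum_{j\ge0}(1-2/Q)^j=Q/2$. By elliptic regularity, solutions of \eqref{eq} are continuous off $M$.

\begin{lemma}[Wolff {\cite[Lemma 1]{W1}}]\label{wolff}
Let $f\ge0$ be a nonzero, compactly supported, integrable function on $\R^N$, and let $\mathcal C\subset\R^N$ be a closed ball. There are points $\zeta_j\in\mathcal C$ and pairwise disjoint convex sets $E_j$ such that
\[
\int_{E_j}e^{\zeta_j\cdot x}f\ge\frac12\int e^{\zeta_j\cdot x}f,\qquad \sum_j|E_j|^{-1}\ge c_N|\mathcal C| .
\]
\end{lemma}

For the elliptic estimates we fix the exponents
\[
n=\min\{Q,N+1\},\quad p_*=\frac{2n}{n+2},\quad p^*=\frac{2n}{n-2},\quad \sigma=1-\frac Nn,\quad \eta_0=\frac{n-N}{2N}\in\Big(0,\frac14\Big].
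\]

\begin{lemma}\label{carl}
There are $c_0,\mu_0,C>0$, depending only on $N$ and $n$, with the following property. Let $\mu\ge\mu_0$, $L=\mu^{1-\eta_0}$ and $P=\dv(G\nabla)$, where $G$ is real, symmetric and
\begin{equation}\label{G}
|G-I|\le c_0,\qquad|\nabla G|\le c_0/\mu\qquad\text{in }\BB_{4L}.
\end{equation}
Let $\vf=\zeta\cdot x+|x|^2/2$ with $|\zeta-\mu e_1|\le L$. If $v\in H^1$ is supported in $\BB_L$ and $Pv\in L^{p_*}$, then for every measurable set $E$,
\begin{equation}\label{carl1}
\mu^\sigma\|e^\vf v\|_{p^*}+(1+\mu^N|E|)^{-1/n}\|e^\vf\nabla v\|_{L^2(E)}\le C\mu^{-\sigma}\|e^\vf Pv\|_{p_*}.
\end{equation}
\end{lemma}

Estimates of this type go back to \cite{W1,KT}. We need this particular uniformity in the parameters, so a proof is given in the Appendix.

\subsection{Statement of the main results}

\begin{thrm}\label{main}
Let $\gamma>0$ and $m,k\ge1$, and let $A$ satisfy \eqref{L}. Let $V\in L^p(B_1)$ and $W\in L^q(B_1)$ with $p>Q/2$ and $q>Q$. If a solution $u$ of \eqref{eq} in $B_1$ vanishes to infinite order at the origin, then $u\equiv0$ in $B_1$.
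\end{thrm}

By linear changes of $z$ and $t$, the theorem also applies at every point of $M$ where $A_{11}$ is a multiple of the identity. It is false for $p<Q/2$ and for $q<Q$. Indeed, by \eqref{id}, near the origin the function $u=e^{-(\log\rho)^2}$ satisfies both $|\Ba u|\le C\rho^{-2}(\log\rho)^2|u|$ and $|\Ba u|\le C\rho^{-1}|\log\rho||Xu|$.

Theorem \ref{main} will be deduced from a bound for the order of vanishing.

\begin{thrm}\label{quant}
Assume \eqref{L} and \eqref{VW}. There are universal constants $R_1\in(0,1)$ and $C$ such that the following holds. If $u$ is a solution of \eqref{eq} in $B_1$ with $|u|\le1$ and $\|u\|_{L^\infty(B_{R_1})}\ge e^{-D}$, $D\ge1$, then
\[
\|u\|_{L^\infty(B_r)}\ge r^{CD^2}\qquad\text{for }0<r\le1/2 .
\]
\end{thrm}

The main tool is the following pointwise Carleman estimate.

\begin{thrm}\label{point}
Assume \eqref{L} and \eqref{VW}, and let $0<a\le1$. There are $\eta,\delta,c_*\in(0,1)$, $R_0\in(0,1/16)$ and $\tau_0\ge1$, depending only on $a$ and universal constants, with the following property. For $\tau\ge\tau_0$ set
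\begin{equation}\label{Phi}
T=\tau\rho^{-a},\qquad\theta=\Big(\frac{|z|}\rho\Big)^{\beta},\qquad \Phi=T+\max\{T^\eta,\,c_*T\theta^{1+\delta}\}.
\end{equation}
Then, for every solution $u$ of \eqref{eq} in $B_1$ and every $x_0\in B_{R_0}\setminus M$,
\begin{equation}\label{pointest}
e^{\Phi(x_0)}|u(x_0)|\le\frac12\,\big\|e^\Phi u\big\|_{L^\infty(\{\rho(x_0)/2<\rho<2\rho(x_0)\})}.
\end{equation}
\end{thrm}

Our last result concerns the endpoint.

\begin{thrm}\label{counter}
Suppose that, for some $\vt\in(0,1]$ and $c>0$,
\begin{equation}\label{dio}
\operatorname{dist}(j\gamma,\mathbb Z)\ge cj^{-1/\vt}\qquad\text{for all integers }j\ge1 .
\end{equation}
If $k\ge2$ and $m>10+(1-\vt)Q$, there are a complex potential $V\in L^{Q/2}(B_1)$ and a Lipschitz function $u\not\equiv0$ such that
\[
\Ba u=Vu\quad\text{in }B_1,\qquad |u|\le Ce^{-c|\log\rho|^{5/4}} .
\]
\end{thrm}

For almost every $\gamma$, and by Roth's theorem \cite{Ro} for every algebraic irrational $\gamma$, condition \eqref{dio} holds for all $\vt<1$. In these cases the theorem applies whenever $m\ge11$ and $k\ge2$. For any irrational $\gamma$ that is not a Liouville number, and any $k\ge2$, it applies for all large $m$.

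\begin{rmrk}
We do not treat the endpoint $q=Q$, nor the endpoint $p=Q/2$ outside the range of Theorem \ref{counter}. Potentials of the critical size $\psi/\rho^2$ are not covered by Theorem \ref{main}. We do not claim that the power $D^2$ or the bound $m\ge11$ is optimal.
\end{rmrk}

\section{Proof of the main results}\label{mn}

\subsection*{Proof of Theorem \ref{point}}

We prove one local result for elliptic operators and one for a slab around $M$, and then combine them. The first begins with a model case.

\begin{lemma}\label{normal}
Let $\mu,L,P$ be as in Lemma \ref{carl}, with $\mu$ sufficiently large in terms of $N$ and $n$. Suppose that $u\in H^1(\BB_{4L})$ satisfies
\[
|Pu|\le V|u|+W|\nabla u|,\qquad\|V\|_{n/2}+\|W\|_n\le1,\qquad |u|\le e^{-\mu x_1-|x|^2}.
\]
Then $|u(0)|\le1/2$.
\end{lemma}

\begin{proof}
Assume that $|u(0)|>1/2$. Take $\chi\in C_0^\infty(\BB_L)$ equal to $1$ on $\BB_{L/2}$, and put $v=\chi u$, $F=Pv$. Then
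\[
|F|\le V|v|+W|\nabla v|+F_0,\qquad F_0=C(1+W)(|u|+|\nabla u|)\mathbf 1_{\{L/2\le|x|\le L\}} .
\]
Let $\vf=\zeta\cdot x+|x|^2/2$ with $|\zeta-\mu e_1|\le L/8$. For $|x|\ge L/2$ we have $e^\vf|u|\le e^{-L^2/16}$. On a unit ball $\vf$ oscillates by at most $C\mu$. The elliptic Caccioppoli and Moser estimates on unit balls therefore give
\[
\|e^\vf F_0\|_{p_*}\le e^{C\mu-L^2/16},\qquad \|e^\vf v\|_{p^*}\ge e^{-C\mu}.
\]
Since $L^2\ge\mu^{3/2}$, it follows from \eqref{carl1} that $F\not\equiv0$ and $\|e^\vf F_0\|_{p_*}\le\frac18\|e^\vf F\|_{p_*}$.

Apply Lemma \ref{wolff} to $f=|e^{|x|^2/2}F|^{p_*}$ and $\mathcal C=\{p_*\zeta:|\zeta-\mu e_1|\le L/8\}$. We obtain weights $\vf_j$ of the above form and disjoint sets $E_j$, with $\sum|E_j|^{-1}\ge cL^N$, such that
\[
I_j:=\|e^{\vf_j}F\|_{p_*}\le2\|e^{\vf_j}F\|_{L^{p_*}(E_j)} .
\]
By H\"older's inequality and \eqref{carl1},
\[
\tfrac12I_j\le C\mu^{-2\sigma}I_j+C\mu^{-\sigma}(1+\mu^N|E_j|)^{1/n}\|W\|_{L^n(E_j)}I_j+\tfrac18I_j .
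\]
Hence $\|W\|^n_{L^n(E_j)}\ge c\mu^{n-N}(1+\mu^N|E_j|)^{-1}$. As $\|W\|_n\le1$ and $\mu$ is large, this forces $\mu^N|E_j|\ge1$. Summing over $j$, we get
\[
1\ge c\mu^{n-2N}\sum_j|E_j|^{-1}\ge c\mu^{n-2N}L^N=c\mu^{(n-N)/2},
\]
which is false for large $\mu$.
\end{proof}

For a Riemannian metric $g$ and a function $\vf$ with $d\vf\ne0$, let $\nu=\nabla_g\vf/|\nabla_g\vf|_g$ and
\[
\mathcal P_g(\vf)=\min\big\{\Hess_g\vf(\nu,\nu)+\Hess_g\vf(\xi,\xi):\ |\xi|_g=1,\ g(\xi,\nu)=0\big\}.
\]
Strong pseudoconvexity means $\mathcal P_g(\vf)>0$. The point of the next statement is that $\mathcal P_g(\vf)$ may be as small as a negative power of the large parameter. Put $C_0=4/\eta_0$.

\begin{prop}\label{ell}
For every $K_1\ge1$ there is $\lambda_0=\lambda_0(K_1,N,n)\ge1$ with the following property. Let $g$ be a smooth metric and $\vf$ a smooth real function on $\BB_1$, with
\[
g\ge K_1^{-1}I,\qquad \|g\|_{C^3}+\|\vf\|_{C^3}\le K_1,\qquad\vf(0)=0,\qquad|\nabla\vf(0)|\ge K_1^{-1}.
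\]
Assume that $\mathcal P_g(\vf)(0)\ge\ve$ for some $\ve\in(0,1]$, and that $G$ is real and symmetric with $\|G-g^{-1}\|_{C^{0,1}}\le\ve/\lambda_0$. Let $u\in H^1(\BB_1)$ satisfy
\[
|\dv(G\nabla u)|\le V|u|+W|\nabla u|,\qquad\|V\|_{n/2}+\|W\|_n\le K_1 .
\]
If $\lambda\ge\lambda_0\ve^{-C_0}$ and $|u|\le e^{-\lambda\vf}$ in $\BB_1$, then $|u(0)|\le1/2$.
\end{prop}

\begin{proof}
Constants may depend on $K_1$. Multiplying the operator by a smooth positive function, or changing coordinates smoothly, only adds bounded first order terms. Thus we may multiply $g$ by a constant and assume that $|\nabla_g\vf(0)|_g=1$ and $\mathcal P_g(\vf)(0)\ge2c\ve$.

Let $\tilde g=e^{2\omega}g$ with $\omega$ linear. Writing $H=\Hess_g\vf(0)$, we have at the origin
\[
\Hess_{\tilde g}\vf=H-d\omega\otimes d\vf-d\vf\otimes d\omega+d\omega(\nu)g .
\]
Choose $d\omega(\nu)=H(\nu,\nu)-c\ve$, and $d\omega(\xi)=H(\nu,\xi)$ for $\xi\perp\nu$. The mixed terms disappear, and $\Hess_{\tilde g}\vf(0)\ge c\ve\tilde g$.

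A quadratic change of coordinates gives $\tilde g(0)=I$, $\nabla\tilde g(0)=0$ and $d\vf(0)=dx_1$. Let $\tilde G$ be the matrix $e^{-2\omega}G$ in the new coordinates. There is $c_1\in(0,1)$ such that, for every sufficiently small $c_2$,
\[
\vf\ge x_1+c_1\ve|x|^2,\qquad|\tilde G-I|+\ve^{-1}|\nabla\tilde G|\le C(c_2+\lambda_0^{-1})\qquad\text{for }|x|\le c_2\ve .
\]
Now set $x=hx'$, with $h=(c_1\ve\lambda)^{-1/2}$, and $\mu=\lambda h\ge\lambda^{1/2}$. Then $\lambda\vf\ge\mu x_1'+|x'|^2$. Since $\ve h=1/(c_1\mu)$, condition \eqref{G} holds if $c_2$ and $\lambda_0^{-1}$ are small. The ball $|x|\le c_2\ve$ becomes a ball of radius $c_1c_2\ve^2\mu$. This exceeds $4\mu^{1-\eta_0}$ for large $\lambda_0$, because $\mu^{\eta_0}\ge\lambda_0^{\eta_0/2}\ve^{-2}$. The norms of the lower order terms are now at most $Ch^\sigma$, and $h\le(c_1\lambda_0)^{-1/2}$. So Lemma \ref{normal} applies.
\end{proof}

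We next check the pseudoconvexity of our weight. Until the end of the proof of Theorem \ref{point} we write
\[
y=|z|^\beta/\beta,\qquad r=(y^2+|t|^2)^{1/2}=\rho^\beta/\beta,\qquad b=a/\beta .
\]
Thus $\theta=y/r$, and $T$ is a constant multiple of $r^{-b}$. For constant positive matrices $A_{11}^0$, $A_{22}^0$, consider on $\R^N\setminus M$ the product metric
\begin{equation}\label{metric}
g=|z|^{2\gamma}(A^0_{11})^{-1}dz\cdot dz+(A^0_{22})^{-1}dt\cdot dt .
\end{equation}

\begin{lemma}\label{convex}
Let $0<\delta\le1/3$. There are $c_*,\ve_0,c>0$, depending on $b,\delta,\gamma,m,k$, such that if $|A_{11}^0-I|+|A_{22}^0-I|\le\ve_0$, then $\phi=r^{-b}(1+c_*\theta^{1+\delta})$ satisfies
\[
|\nabla_g\phi|_g\ge cr^{-b-1},\qquad\mathcal P_g(\phi)\ge cr^{-b-2}\theta^{3\delta-1}.
\]
\end{lemma}

\begin{proof}
By homogeneity we may work at a point where $r=1$, so that $\theta=y$. Let $g_0=g_z+|dt|^2$, where $g_z=|z|^{2\gamma}|dz|^2$. We use the subscript $0$ for quantities computed in $g_0$, and $v_z$ for the $z$-part of a vector $v$. The gradient of $y^2/2$ is $\beta^{-1}z\cdot\nabla_z$, and the Lie derivative of $g_0$ along this field is $2g_z$. Therefore
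\[
|dy|_0=|dr|_0=1,\qquad\Hess_0(y^2/2)=g_z,\qquad\Hess_0(r^2/2)=g_0 .
\]
It follows that, at $r=1$,
\[
\Hess_0r^{-b}=b\big((b+2)dr^2-g_0\big),\qquad
\Hess_0y^{1+\delta}=(1+\delta)y^{\delta-1}\big(g_z-(1-\delta)dy^2\big)\ge\delta y^{\delta-1}g_z .
\]
Since $\phi=r^{-b}+c_*y^{1+\delta}r^{-1-\delta-b}$, we obtain $d\phi=-b\,dr+O(c_*)$ and
\[
\Hess_0\phi\ge b\big((b+2)dr^2-g_0\big)+c_*\delta y^{\delta-1}g_z-Cc_*g_0 .
\]
Here and below $C$ is independent of $c_*,\ve_0\le1$. As a function of $(y,t)$, $\phi$ satisfies
\begin{equation}\label{dy}
\partial_y\phi=c_*(1+\delta)y^\delta+O(y).
\end{equation}
Both $g$ and $g_0$ are products whose second factor is constant. Their Christoffel symbols thus involve only $z$-indices, and they differ by $O(\ve_0/|z|)$. Hence
\[
|(\Hess_g\phi-\Hess_0\phi)(v,v)|\le C\ve_0y^{-1}|\partial_y\phi||v_z|_0^2\le C\ve_0(1+c_*y^{\delta-1})|v_z|_0^2 .
\]
For the vectors in the definition of $\mathcal P_g(\phi)$, the lengths $|\nu|_0$ and $|\xi|_0$ are $1+O(\ve_0)$, and $dr(\nu)=-1+O(\ve_0+c_*/b)$. Taking $c_*$ and $\ve_0$ small we conclude that
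\[
\mathcal P_g(\phi)\ge\tfrac12b^2+\tfrac12c_*\delta y^{\delta-1}|\nu_z|_0^2 .
\]
Finally $|\nu_z|_0\ge c|\partial_y\phi|$, because $g$ is a product. By \eqref{dy}, this is at least $cy^\delta$ when $y$ is below a fixed positive number. For the remaining $y$ the term $b^2/2$ suffices.
\end{proof}

We turn to the slab. Let $A^0=\operatorname{diag}(A^0_{11},A^0_{22})$ be constant, with $\Lambda^{-1}I\le A^0\le\Lambda I$. Let $\La_0$ be the corresponding operator, $\nu\in\R^k$ a unit vector, and $P_0=e^{\nu\cdot t}\La_0e^{-\nu\cdot t}$. For $R\ge1$ put $Y=R^\beta$, and let $\mathcal E_R$ be the completion of $C_0^\infty(\{|z|<2R\})$ in the norm $\|X\cdot\|_2$. Poincar\'e's inequality in $z$ gives
\begin{equation}\label{poin}
\|w\|_2\le CR\|Xw\|_2,\qquad w\in\mathcal E_R .
\end{equation}

\begin{lemma}\label{slab}
If $w\in\mathcal E_R$ is supported in $\{|z|\le R\}$, then $\|Xw\|_2\le CY^5\|P_0w\|_{\mathcal E_R^*}$.
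\end{lemma}

\begin{proof}
We first prove that if $w_1\in\mathcal E_R$ is supported in $\{|z|\le3R/2\}$, then
\begin{equation}\label{slab2}
\|Xw_1\|_2\le CR^{3\beta+1}\|P_0w_1\|_2 .
\end{equation}
Let $h$ and $f$ be the Fourier transforms in $t$ of $w_1$ and $P_0w_1$, at a frequency $\xi$. Then
\[
\dv_z(A^0_{11}\nabla_zh)+\mu|z|^{2\gamma}h=f,\qquad\mu=-A_{22}^0(\xi+i\nu)\cdot(\xi+i\nu),
\]
and $h\in H^2(\R^m)$ for almost every $\xi$. Put $E=\int A_{11}^0\nabla h\cdot\nabla\bar h$ and $J=\int|z|^{2\gamma}|h|^2$. Multiplication by $\bar h$ gives
\begin{equation}\label{en}
-E+\mu J=\int f\bar h,\qquad\Big|\int f\bar h\Big|\le CR\|f\|_2E^{1/2}.
\end{equation}
If $|\xi|$ exceeds a suitable constant, then $\re\mu\le-c|\xi|^2$, and \eqref{en} gives $E+|\xi|^2J\le CR^2\|f\|_2^2$.

For the other frequencies $|\mu|\le C$, and we use the Pohozaev identity
\[
\re\int f\,z\cdot\nabla\bar h=\frac{m-2}2E-\frac{m+2\gamma}2(\re\mu)J-\im\mu\ \im\int|z|^{2\gamma}h\,z\cdot\nabla\bar h .
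\]
Eliminating $(\re\mu)J$ by means of \eqref{en}, we find
\[
\beta E\le CR\|f\|_2E^{1/2}+CR^\beta|\im\mu|J^{1/2}E^{1/2}.
\]
The imaginary part of \eqref{en} gives $|\im\mu|^2J\le CR\|f\|_2E^{1/2}$. Consequently $E^{1/2}\le CR^{2\beta+1}\|f\|_2$. Moreover $|\xi|J^{1/2}\le CR^\beta E^{1/2}$. Plancherel's theorem now yields \eqref{slab2}.

For the general case, use the Lax--Milgram lemma to find $w_0\in\mathcal E_R$ with $\La_0w_0=P_0w$ and $\|Xw_0\|_2\le C\|P_0w\|_{\mathcal E_R^*}$. Let $\chi(z)$ be a smooth cutoff at scale $R$, equal to $1$ near $\{|z|\le R\}$ and supported in $\{|z|\le3R/2\}$. Then
\[
P_0(w-\chi w_0)=-[\La_0,\chi]w_0-|z|^{2\gamma}\big(A^0_{22}\nu\cdot\nu-2A^0_{22}\nu\cdot\nabla_t\big)(\chi w_0).
\]
By \eqref{poin}, the $L^2$ norm of the right-hand side is at most $CR^{2\beta-1}\|Xw_0\|_2$. Apply \eqref{slab2} to $w_1=w-\chi w_0$.
\end{proof}

\begin{prop}\label{layer}
Let $Y=R^\beta$ exceed a universal constant, and let $u$ be a solution of \eqref{eq} in $\mathcal D=\{|z|<2R,\ |t|<2Y^9\}$. Assume that in $\mathcal D$ the quantities
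\[
\|A-A^0\|_\infty,\quad\|V\|_{Q/2},\quad\|V\|_{q/2},\quad\|W\|_Q,\quad\|W\|_q
\]
are at most $Y^{-8}$. Assume also that $e^{\nu\cdot t}|u|\le1$ in $\mathcal D$, and that $e^{\nu\cdot t}|u|\le e^{-\sqrt Y}$ where $|z|\ge R/4$. Then $|u|\le1/4$ almost everywhere in $\{|z|<R/4,\ |t|<1\}$.
\end{prop}

\begin{proof}
Let $\omega=\nu\cdot t-Y^{-8}|t|$. Let $\chi$ be a cutoff with $|X\chi|\le C$, equal to $1$ on $\{|z|\le R/2,\ |t|\le Y^9/2\}$ and supported in $\{|z|\le R,\ |t|\le Y^9\}$. Put $v=\chi u$ and $w=e^\omega v$. For $\phi\in\mathcal E_R$ with $\|X\phi\|_2\le1$ we have
\begin{equation}\label{form}
\int AXv\cdot X(e^\omega\bar\phi)=\int A(Xw-wX\omega)\cdot(X\bar\phi+\bar\phi X\omega).
\end{equation}
If $A$ and $\omega$ are replaced by $A^0$ and $\nu\cdot t$, the right-hand side becomes $-\langle P_0w,\phi\rangle$. By \eqref{poin} we have $\||z|^\gamma w\|_2\le CY\|Xw\|_2$, and similarly for $\phi$. So the replacement causes an error of at most $CY^{-6}\|Xw\|_2$.

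We estimate the left-hand side of \eqref{form} by \eqref{cut}. By \eqref{sob}, the first integral in \eqref{cut} is at most $CY^{-7}\|Xw\|_2$. Within distance $1$ of $\supp X\chi$ we have $e^\omega|u|\le e^{-\sqrt Y}$. Applying \eqref{moser} on unit balls, we see that the second integral is at most $Y^Ce^{-\sqrt Y}$. Lemma \ref{slab} now gives
\[
\|Xw\|_2\le CY^{-1}\|Xw\|_2+Y^Ce^{-\sqrt Y}.
\]
We absorb the first term. The conclusion follows from \eqref{poin} and \eqref{moser}, since $Y^Ce^{-\sqrt Y}\to0$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{point}]
Set
\[
\eta=\frac{\kappa}{100\beta},\qquad\delta=\frac{\eta}{4C_0},
\]
and take $c_*$ from Lemma \ref{convex}. We shall choose $R_0$ small and then $\tau_0$ large. Note that $T\ge\tau_0$ in $B_1$. Let $x_0=(z_0,t_0)$, and let $\mathcal M$ be the norm on the right of \eqref{pointest}. We may assume that $\mathcal M>0$.

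\smallskip
\emph{Case 1: $c_*T\theta^{1+\delta}\ge T^\eta$ at $x_0$.}
The function $\Phi_2=T(1+c_*\theta^{1+\delta})$ satisfies $\Phi_2\le\Phi$, with equality at $x_0$. Let $T_0,\theta_0,r_0,y_0$ denote values at $x_0$, and let $\ell=|z_0|$. Introduce coordinates $x'\in\BB_1$ by
\[
z=z_0+\ve_1\ell z',\qquad t=t_0+\ve_1\ell^\beta t' .
\]
Here $\ve_1$ is a universal constant, so small that $|z|$ and $\rho$ differ from their values at $x_0$ by a factor less than $2$. Up to bounded first order terms, $(\ve_1\ell)^2(\ell/|z|)^{2\gamma}\La$ becomes $\dv(G\nabla)$, where
\[
G=SAS,\qquad S=\operatorname{diag}\big((\ell/|z|)^\gamma I,\ I\big).
\]
Let $g$ be the metric \eqref{metric} with $A^0_{ii}=A_{ii}(x_0)$, and let $g'=(\ve_1\ell^\beta)^{-2}g$. In the new coordinates $(g')^{-1}=SA^0S$. By \eqref{L} and \eqref{hol},
\begin{equation}\label{pert}
\|G-(g')^{-1}\|_{C^{0,1}}\le C\ell^\kappa\le CR_0^\kappa\theta_0^{\kappa/\beta}\le CR_0^\kappa\theta_0^{3\delta}.
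\end{equation}
The rescaled $V$ and $W$ are bounded in $L^{q/2}$ and $L^q$, since $q>Q$.

Put $\lambda=T_0\theta_0$ and $\vf=(\Phi_2-\Phi_2(x_0))/\lambda$. The $x'$-derivatives of $r^2/r_0^2$ are $O(\theta_0)$, and those of $y/y_0$ are bounded. Hence $\vf$ is bounded in $C^3$. For small $R_0$, Lemma \ref{convex} applies to $g$. As $\ell^\beta=\beta r_0\theta_0$, it gives
\[
|\nabla\vf(0)|\ge c,\qquad\mathcal P_{g'}(\vf)(0)\ge\ve:=c\,\theta_0^{3\delta}.
\]
These bounds determine $K_1$ and $\lambda_0$ in Proposition \ref{ell}, independently of $R_0$ and $\tau$. By \eqref{pert}, the condition on $G$ holds if $R_0$ is small. The assumption of this case gives $\lambda\ge T_0^\eta$, and so $\theta_0\ge1/T_0$. Therefore
\[
\lambda_0\ve^{-C_0}\le CT_0^{3C_0\delta}=CT_0^{3\eta/4}\le\lambda
\]
for large $\tau_0$. Proposition \ref{ell}, applied to $e^{\Phi(x_0)}u/\mathcal M$, gives \eqref{pointest}.

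\smallskip
\emph{Case 2: $c_*T\theta^{1+\delta}<T^\eta$ at $x_0$.}
Now $\theta(x_0)$ is small, so $T_1=T(0,t_0)$ is comparable to $T(x_0)$. Since $\delta\le\eta$,
\begin{equation}\label{thin}
T_1\theta(x_0)\le CT_1^{2\eta}.
\end{equation}
Put
\[
h=\frac{|t_0|}{bT_1},\qquad\nu=-\frac{t_0}{|t_0|},\qquad Y=R^\beta=T_1^{4\eta},
\]
and introduce coordinates by $z=h^{1/\beta}z'$, $t=t_0+ht'$. Let $\mathcal D$ be the box of Proposition \ref{layer} in these coordinates. On $\mathcal D$ we have $r/|t_0|=1+O(Y^9/T_1)$. Thus $\mathcal D$ lies in the annulus in \eqref{pointest}, and on $\mathcal D$ the function $\theta$ is comparable to $|z'|^\beta/T_1$. By \eqref{thin}, the point $x_0$ has $|z'|<R/4$ and $t'=0$.

Taylor's formula in the variables $(y,t)$ gives $T=T_1+\nu\cdot t'+O(Y^{18}/T_1)$ on $\mathcal D$. As $72\eta<1$, we obtain
\[
T+T^\eta=\Phi(x_0)+\nu\cdot t'+o(1)\qquad\text{on }\mathcal D,
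\]
uniformly as $\tau_0\to\infty$. Where $|z'|\ge R/4$ we have in addition
\[
c_*T\theta^{1+\delta}\ge cYT_1^{-\delta}\ge cT_1^{3\eta}\ge T^\eta+\sqrt Y .
\]
So $\tilde u=e^{\Phi(x_0)}u/(2\mathcal M)$ satisfies the two pointwise bounds required in Proposition \ref{layer}.

In the original coordinates, $\mathcal D$ lies in $\{|z|\le C\ell,\ |t-t_0|\le C\ell^\beta\}$, where $\ell=(hY^9)^{1/\beta}\le CT_1^{-1/(2\beta)}$. Take $A^0=A(0,t_0)$, which is block diagonal by \eqref{L}. By \eqref{hol}, \eqref{VW}, scaling and H\"older's inequality, the five quantities in Proposition \ref{layer} are at most
\[
C\ell^\kappa\le CT_1^{-50\eta}\le Y^{-8}.
\]
That proposition, and the continuity of $u$ at $x_0$, give $|\tilde u(x_0)|\le1/4$. This is \eqref{pointest}.
\end{proof}

\subsection*{Proof of Theorem \ref{quant}}

To use the weight \eqref{Phi} we need exponential smallness near the origin. It will come from a perturbation argument, in which polynomial losses do no harm.

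Let $\mathcal E$ be the completion of $C_0^\infty(\R^N\setminus\{0\})$ in the norm $\|X\cdot\|_2$. For $v\in\mathcal E$ with compact support in $B_1\setminus\{0\}$, put
\[
\mathcal N_\alpha(v)=\sup\Big\{\Big|\int Xv\cdot X(\rho^{-\alpha}\bar\phi)\Big|:\ \phi\in\mathcal E,\ \|X\phi\|_2\le1\Big\}.
\]

\begin{lemma}\label{model}
For such $v$ and every $\alpha\ge1$,
\[
\|X(\rho^{-\alpha}v)\|_2\le C\alpha\big(\mathcal N_\alpha(v)+\mathcal N_{\alpha+\kappa/2}(v)\big).
\]
Moreover, Hardy's inequality $\|\rho^{-1}\phi X\rho\|_2\le C\|X\phi\|_2$ holds in $\mathcal E$.
\end{lemma}

\begin{proof}
Write $x=\delta_{e^{-s}}\omega$, with $\omega\in\Sigma=\{\rho=1\}$, so that $dx=e^{-Qs}ds\,d\omega$ for a finite measure $d\omega$ on $\Sigma$. By \eqref{id},
\[
|Xv|^2=\rho^{-2}\psi|Zv|^2+|X^\perp v|^2,\qquad X^\perp=X-\rho^{-1}(X\rho)Z .
\]
The fields $X^\perp$ are homogeneous and tangent to the level sets of $\rho$. Consider the form
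\[
\int_\Sigma\Big(|X^\perp f|^2+\frac{(Q-2)^2}4\psi|f|^2\Big)d\omega
\]
on Lipschitz functions. It is closable in $\mathcal H=L^2(\Sigma,\psi\,d\omega)$, since its coefficients are smooth and $\psi>0$ off the null set $\Sigma\cap M$. Its closure is $\|\Gamma f\|_{\mathcal H}^2$, for a self-adjoint operator $\Gamma\ge(Q-2)/2>0$. With $\tilde v=\rho^{(Q-2)/2}v$ we have
\[
\|Xv\|_2^2=\int_\R\big(\|\partial_s\tilde v\|_{\mathcal H}^2+\|\Gamma\tilde v\|_{\mathcal H}^2\big)ds .
\]
This identifies $\mathcal E$ with $H^1(\R;\mathcal H)\cap L^2(\R;D(\Gamma))$, and proves Hardy's inequality.

Take the Fourier transform in $s$, with dual variable $\xi$. As a form in $\rho^{-\alpha}v$ and $\phi$, the integral defining $\mathcal N_\alpha$ has the symbol $(\xi+i\alpha)^2+\Gamma^2$. For $\lambda>0$,
\[
\frac{\xi^2+\lambda^2}{|(\xi+i\alpha)^2+\lambda^2|}\le\frac{|\xi+i\lambda|}{|\xi+i(\lambda-\alpha)|}\le1+\frac\alpha{|\lambda-\alpha|}.
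\]
Let $\Pi$ be the spectral projection of $\Gamma$ on $\{|\lambda-\alpha|\ge\kappa/4\}$. On the complementary set, $|\lambda-\alpha-\kappa/2|\ge\kappa/4$. Hence
\[
\|X(\rho^{-\alpha}\Pi v)\|_2\le C\alpha\,\mathcal N_\alpha(v),\qquad
\|X(\rho^{-\alpha-\kappa/2}(1-\Pi)v)\|_2\le C\alpha\,\mathcal N_{\alpha+\kappa/2}(v).
\]
The function $(1-\Pi)v$ is supported in $\{s\ge0\}$. On such functions, multiplication by $\rho^{\kappa/2}=e^{-\kappa s/2}$ is bounded in $\mathcal E$. The lemma follows.
\end{proof}

\begin{prop}\label{three}
Let $\alpha$ exceed a universal constant, and let $R=\alpha^{-8/\kappa}$ and $0<r\le R/100$. If $u$ is a solution of \eqref{eq} with $|u|\le1$ in $B_1$, then
\[
\|u\|_{L^\infty(B_{R/16})}\le2^{-\alpha}+r^{-2\alpha}\|u\|_{L^\infty(B_r)} .
\]
\end{prop}

\begin{proof}
Let $\chi(\rho)$ be a cutoff, equal to $1$ for $r/2\le\rho\le R/2$ and supported in $r/4\le\rho\le R$. Put $v=\chi u$ and $w=\rho^{-\alpha}v$. Let $\alpha'\in\{\alpha,\alpha+\kappa/2\}$ and $\|X\phi\|_2\le1$. Hardy's inequality gives
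\[
\|\rho^{-\alpha}Xv\|_2\le C\alpha\|Xw\|_2,\qquad\|\rho^{\alpha'}X(\rho^{-\alpha'}\phi)\|_2\le C\alpha .
\]
By \eqref{hol}, \eqref{VW} and H\"older's inequality,
\[
\|\rho^{-\kappa/2}(A-I)\|_{L^\infty(B_R)}+\|\rho^{-\kappa/2}V\|_{L^{Q/2}(B_R)}+\|\rho^{-\kappa/2}W\|_{L^Q(B_R)}\le CR^{\kappa/2}=C\alpha^{-4}.
\]
Write $I=A+(I-A)$ in the integral defining $\mathcal N_{\alpha'}(v)$, and apply \eqref{cut} with the test function $\rho^{-\alpha'}\phi$. We use \eqref{sob} for the lower order terms and \eqref{moser} on the support of $X\chi$. Since $\alpha\le1/R\le1/r$, the result is
\[
\mathcal N_{\alpha'}(v)\le C\alpha^{-2}\|Xw\|_2+R^{-C}(R/2)^{-\alpha}+r^{-C}(r/4)^{-\alpha}\|u\|_{L^\infty(B_r)} .
\]
Insert this in Lemma \ref{model} and absorb the first term. By \eqref{sob},
\[
\|u\|_{L^2(B_{R/8})}\le C(R/8)^\alpha\|Xw\|_2+C\|u\|_{L^\infty(B_r)}\le R^{-C}4^{-\alpha}+r^{-C-\alpha}\|u\|_{L^\infty(B_r)} .
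\]
Passing to $L^\infty(B_{R/16})$ by \eqref{moser} costs one more factor $R^{-C}$. The claim follows for large $\alpha$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{quant}]
We use Theorem \ref{point} with $a=\kappa/24$, and set $R_1=3^{-1/a}R_0$. Note that $T\le\Phi\le2T$. With large universal constants $C_1,C_2$, let
\[
\tau=C_1D,\qquad\alpha=C_2\tau^{3/2},\qquad R=\alpha^{-8/\kappa},\qquad T_*=\tau R_0^{-a}.
\]
Suppose that $\|u\|_{L^\infty(B_r)}\le r^{3\alpha}$ for some $r\le R/100$. Proposition \ref{three} gives $|u|\le2^{1-\alpha}$ in $B_{R/16}$. On $B_{R/16}\setminus B_{R/32}$ we have $\Phi\le C\tau\alpha^{1/3}\le\alpha/2$, and hence $e^\Phi|u|\le1$. On $B_{2R_0}\setminus B_{R_0}$ we have $e^\Phi|u|\le e^{2T_*}$.

By Theorem \ref{point}, between these two shells $e^\Phi|u|$ is at most half of its essential supremum over $B_{2R_0}\setminus B_{R/32}$. That supremum is finite, so it does not exceed $e^{2T_*}$. Since $\Phi\ge3T_*$ in $B_{R_1}$, we get
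\[
\|u\|_{L^\infty(B_{R_1})}\le\max\{e^{-T_*},2^{1-\alpha}\}<e^{-D},
\]
contrary to the assumption.

Thus $\|u\|_{L^\infty(B_r)}\ge r^{3\alpha}$ for all $r\le R/100$. For $R/100\le r\le1/2$, the norm is at least $(R/100)^{3\alpha}\ge r^{C\alpha\log\alpha}$. As $\alpha\log\alpha\le CD^2$, the theorem is proved.
\end{proof}

\subsection*{Proof of Theorem \ref{main}}

\begin{proof}
By \eqref{moser}, $u$ is locally bounded. For small $r$ and $\ve$, splitting according to whether $|z|\ge\ve\rho$ gives
\[
\int_{B_r}|u|^2\le\ve^{-2\gamma}\int_{B_r}|u|^2\psi+C\ve^m .
\]
Taking for $\ve$ a high power of $r$ and using \eqref{moser}, we see that $\|u\|_{L^\infty(B_r)}=O(r^j)$ for every $j$. Theorem \ref{quant}, applied to a multiple of $u\circ\delta_{1/2}$, shows that $u=0$ near the origin.

Every component of $B_1\setminus M$ meets every neighborhood of the origin. It remains to use weak unique continuation for elliptic operators \cite{W1,KT}. For completeness we derive it, for all $N\ge2$, from Proposition \ref{ell}.

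If $u\not\equiv0$, some ball in $B_1\setminus M$ on which $u$ vanishes touches $\supp u$ at a point not in $M$. After an affine change of variables and a large dilation, this point is $0$, the leading matrix is as close to $I$ in $C^{0,1}(\BB_1)$ as we wish, and $\supp u\cap\BB_1\subset\{x_1\le|x|^2/100\}$. Let
\[
\vf=x_1+\tfrac54x_1^2-\tfrac14|x|^2 .
\]
In $\BB_{1/100}$ we have $\mathcal P_I(\vf)\ge1$, and $\vf\le-|x|^2/8$ on the support of $u$. For large $\lambda$, Proposition \ref{ell} applies after a fixed dilation around each point of $\BB_{1/200}$. It shows that there $e^{\lambda\vf}|u|$ is at most half of its supremum over $\BB_{1/100}$. This supremum is therefore at most $Ce^{-c\lambda}$. Letting $\lambda\to\infty$ we find that $u=0$ near $0$, a contradiction.
\end{proof}

\subsection*{Proof of Theorem \ref{counter}}

\begin{proof}
It suffices to construct $u$ in a small ball $B_{R_*}$ and then dilate. Put
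\[
w_1=z_1+iz_2,\qquad w_2=t_1+it_2,\qquad z''=(z_3,\dots,z_m),\qquad\mathcal O=\{w_1w_2=0\}.
\]
Note that $M\subset\mathcal O$. Until the last step we work off $\mathcal O$.

\smallskip
\emph{Step 1: homogeneous solutions with nearly equal degrees.}
The multiples of $\gamma$ by any $J$ consecutive integers are $CJ^{-\vt}$-dense modulo $1$. Indeed, Dirichlet's theorem gives a reduced fraction $l/d$ with $d\le J$ and $|d\gamma-l|\le1/J$, and \eqref{dio} forces $d\ge cJ^\vt$. Modulo $1$, any $d$ consecutive multiples of $\gamma$ are within $1/J$ of the $d$ points of a translate of $d^{-1}\mathbb Z$.

For every large $j$ we can therefore choose positive integers $a_j,b_j$ such that
\[
d_j:=a_j+\beta b_j=\sqrt j+O(j^{-\vt/2}),\qquad
\frac{\beta b_j}{\sqrt j}\in\begin{cases}[1/5,2/5],&j\text{ even},\\ [3/5,4/5],&j\text{ odd}.\end{cases}
\]
The numbers $a_j$, $b_j$, $|a_{j+1}-a_j|$ and $|b_{j+1}-b_j|$ are all comparable to $\sqrt j$. The functions $h_j=w_1^{a_j}w_2^{b_j}$ satisfy $\Ba h_j=0$ and $Zh_j=d_jh_j$.

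\smallskip
\emph{Step 2: the building blocks.}
Define
\[
s=\log\frac1\rho,\qquad\Theta(\rho)=\rho^2s^{-1/4},\qquad\varsigma^2=|z''|^2+\Theta(\rho),\qquad S=\log\frac1\varsigma .
\]
Then $S=s+O(\log s)$. Let $\omega(x)=(1-x^2)^{-1}$ for $|x|<1$, and put
\[
\omega_j=\omega(\sqrt S-j),\qquad G_j(S)=d_jS-\tfrac45S^{5/4}-\sqrt j\,\omega_j,\qquad U_j=h_je^{G_j(S)}
\]
for $|\sqrt S-j|<1$. Elsewhere $U_j=0$.

Fix a zone $j<\sqrt S<j+1$, in which only $U_j$ and $U_{j+1}$ are nonzero. Write $\mu=\sqrt j$, and let $l\in\{j,j+1\}$. In the zone, $s$ is comparable to $\mu^4$, and $\varsigma^{-1}\le C\mu^{1/2}/\rho$. Also $S^{1/4}=\mu+O(1/\mu)$, so that
\begin{equation}\label{Gder}
|G_l^{(\nu)}(S)|\le C_\nu\,\mu^{-\vt}\omega_l^{\nu+1},\qquad\nu\ge1 .
\end{equation}
We have $\Ba U_l=V_lU_l$, where
\begin{equation}\label{Vl}
V_l=G_l'\big(2X\log h_l\cdot XS+\Ba S\big)+\big(G_l''+(G_l')^2\big)|XS|^2 .
\end{equation}
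Since $h_l$ does not depend on $z''$, the identities \eqref{id} give
\begin{equation}\label{ids}
X\log h_l\cdot X\varsigma^2=d_l\psi\frac{\Theta'}\rho,\qquad
\Ba\varsigma^2=2(m-2)+\psi\Big(\Theta''+\frac{Q-1}\rho\Theta'\Big).
\end{equation}
Both expressions are bounded; this is the reason for the factor $s^{-1/4}$ in $\Theta$. Moreover $|X\varsigma^2|\le C\varsigma$. Therefore
\begin{equation}\label{Vbound}
|V_l|\le C\mu^{-\vt}\omega_l^4\varsigma^{-2}.
\end{equation}

\smallskip
\emph{Step 3: comparison of neighboring blocks.}
Let
\[
R=\frac{U_{j+1}}{U_j},\qquad H=\log\frac{e\rho}{|w_1|}+\log\frac{e\rho^\beta}{|w_2|}\ge2,\qquad\mathcal V=\mu^{-\vt}H^4\varsigma^{-2}.
\]
Because $(d_{j+1}-d_j)(S-s)$ is bounded,
\[
\big|\log|R|+\sqrt{j+1}\,\omega_{j+1}-\sqrt j\,\omega_j\big|\le C\mu H .
\]
One of $\omega_j,\omega_{j+1}$ is at most $4/3$. Hence there is $C_1$ such that, for $\{l,l'\}=\{j,j+1\}$,
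\begin{equation}\label{dom}
\omega_l\ge C_1H\quad\Longrightarrow\quad|U_l|\le e^{-\mu\omega_l/2}|U_{l'}| .
\end{equation}
From \eqref{Vbound} and \eqref{dom} we get $|\Ba(U_j+U_{j+1})|\le C\mathcal V(|U_j|+|U_{j+1}|)$. In particular,
\begin{equation}\label{away}
|\Ba(U_j+U_{j+1})|\le C\mathcal V|U_j+U_{j+1}|\qquad\text{where }|1+R|\ge1/2 .
\end{equation}

\smallskip
\emph{Step 4: correction near the zeros.}
On the set $\{|1+R|\le1/2\}$ we have $\omega_j,\omega_{j+1}\le C_1H$, by \eqref{dom}. Define a length $\ell$ by
\[
\ell^{-1}=|w_1|^{-1}+|z|^\gamma|w_2|^{-1}.
\]
Then $\ell\le|z|\le\rho$ and $\rho^\beta/|w_2|\le(\rho/\ell)^\beta$, so $H\le C\log(e\rho/\ell)$. Write $f\in\mathcal S(F)$ if, on this set,
\[
|X_{i_1}\cdots X_{i_\nu}f|\le C_\nu F\,(\mu/\ell)^\nu\qquad\text{for all }\nu\ge0,
\]
with constants independent of $j$. Differentiating the explicit formulas, we find
\[
X\log h_l\in\mathcal S(\mu/\ell),\qquad\psi,\,X\rho\in\mathcal S(1),\qquad X\varsigma^2\in\mathcal S(\varsigma),\qquad XS\in\mathcal S(\varsigma^{-1}),
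\]
and the two expressions in \eqref{ids} belong to $\mathcal S(1)$. Since $H\varsigma^{-1}\le C\mu/\ell$, the chain rule and \eqref{Gder} give $G_l^{(\nu)}(S)\in\mathcal S(\mu^{-\vt}H^{\nu+1})$ for $\nu\ge1$. Thus, by \eqref{Vl},
\[
V_l\in\mathcal S(\mathcal V),\qquad X\log U_l\in\mathcal S(\mu/\ell),\qquad R\in\mathcal S(1).
\]
Next,
\[
\Big|X\log\frac{h_{j+1}}{h_j}\Big|^2=\frac{2(a_{j+1}-a_j)^2}{|w_1|^2}+\frac{2(b_{j+1}-b_j)^2|z|^{2\gamma}}{|w_2|^2}\ge\frac{c\mu^2}{\ell^2},
\]
whereas $|G_l'XS|\le CH^2\mu^{1/2}/\rho\le C\mu^{1/2}/\ell$. So $|X\log R|\ge c\mu/\ell$, and
\[
B:=\frac{V_{j+1}-V_j}{2|X\log R|^2}\in\mathcal S(\mathcal V\ell^2/\mu^2),\qquad \mathcal V\ell^2/\mu^2\le C/\mu .
\]

Let $\chi$ be a smooth cutoff with values in $[0,1]$, equal to $1$ on $[0,1/4]$ and supported in $[0,1/2)$. In the zone we define
\[
E=B\,|1+R|^2\chi(|1+R|),\qquad u=U_j(1+R+E).
\]
For large $j$ we have $|u|\ge\frac12|U_j||1+R|$. A direct computation gives
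\begin{equation}\label{Bu}
\Ba u=V_ju+U_j\big[(V_{j+1}-V_j)R+2X\log U_j\cdot XE+\Ba E\big].
\end{equation}
Where $1/4\le|1+R|\le1/2$, the bracket is $O(\mathcal V)$. Where $|1+R|\le1/4$, we have $X\log U_j\cdot XE=O(\mathcal V|1+R|)$ and
\[
\Ba E=2B|XR|^2+O(\mathcal V|1+R|)=(V_{j+1}-V_j)|R|^2+O(\mathcal V|1+R|).
\]
As $R+|R|^2=R(1+\bar R)$, the bracket in \eqref{Bu} is then $O(\mathcal V|1+R|)$. Together with \eqref{away}, this proves that throughout the zone
\begin{equation}\label{final}
|\Ba u|\le C\mathcal V|u| .
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
Near a point off $\mathcal O$ where $\sqrt S=j$, the corrections $E$ of both adjacent zones vanish, and $u=U_{j-1}+U_j+U_{j+1}$. So $u$ is smooth in $B_{R_*}\setminus\mathcal O$ and is not identically zero. In each zone,
\begin{gather*}
|u|+|Xu|\le C\frac\mu\ell\sum_l\omega_l^2|U_l|,\\
|U_l|\le\Big(\frac{|w_1|}\rho\Big)^{a_l}\Big(\frac{|w_2|}{\rho^\beta}\Big)^{b_l}e^{C\mu\log\mu-\frac45S^{5/4}-\mu\omega_l}.
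\end{gather*}
Since $|\nabla u|\le|z|^{-\gamma}|Xu|$ and $a_l,b_l$ are large, it follows that $|u|+|\nabla u|\le e^{-s^{5/4}/2}$.

The set $\mathcal O$ is a union of two subspaces of codimension two. Hence $u$ extends to a Lipschitz function. Define $V=\Ba u/u$ where $u\ne0$ off $\mathcal O$, and $V=0$ elsewhere. By \eqref{final}, $|V|\le C\mathcal V$ and $\Ba u=Vu$ off $\mathcal O$.

On the shell $\{\nu<s<\nu+1\}$, $\mu$ is comparable to $\nu^{1/4}$, and
\[
\mathcal V\le\frac{C\mu^{1-\vt}H^4}{\rho^2+\mu|z''|^2}.
\]
Dilate the shell to unit size. There $H\le C(1+|\log|w_1||+|\log|w_2||)$, which is independent of $z''$ and has integrable powers. Integrating first in $z''\in\R^{m-2}$, and using $Q>m-2$, we obtain
\[
\int_{\{\nu<s<\nu+1\}}|V|^{Q/2}\le C\mu^{\frac{(1-\vt)Q-(m-2)}2}\le C\nu^{\frac{(1-\vt)Q-(m-2)}8}.
\]
This is summable in $\nu$, because $m>10+(1-\vt)Q$. Thus $V\in L^{Q/2}(B_{R_*})$.

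Finally, if $\chi_\ve$ cuts off the $\ve$-neighborhood of $\mathcal O$, then $\int|Xu||X\chi_\ve|=O(\ve)$. So $\Ba u=Vu$ holds weakly in all of $B_{R_*}$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{carl}]
Let $P_\vf=e^\vf Pe^{-\vf}$. For large $\mu$ we have $\mu/2\le|\nabla\vf|\le2\mu$ in $\BB_{4L}$. Put
\[
\|w\|_H^2=\|\nabla w\|_2^2+\mu^2\|w\|_2^2,
\]
and let $H^*$ be the dual space with respect to the $L^2(\R^N)$ pairing.

\smallskip
\emph{Step 1: the $L^2$ estimate.}
Let $w\in H^2$ have compact support in $\BB_{3L}$. With $\mathcal Y=G\nabla\vf\cdot\nabla$, $\Gamma=G\nabla\vf\cdot\nabla\vf$ and $S=P+\Gamma$, we have
\[
P_\vf=S-2\mathcal Y-\dv\mathcal Y .
\]
By \eqref{G}, the Jacobian matrix of $\mathcal Y$ is $I+O(c_0)$, $\mathcal YG=O(c_0)$ and $\mathcal Y\Gamma=(2+O(c_0))\Gamma$. Integration by parts gives
\begin{gather*}
2\re\langle Pw,\mathcal Yw\rangle=(N-2+O(c_0))\|\nabla w\|_2^2,\\
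2\re\langle\Gamma w,\mathcal Yw\rangle=-(N+2+O(c_0))\int\Gamma|w|^2 .
\end{gather*}
Also $\re\langle P_\vf w,w\rangle=-\int G\nabla w\cdot\nabla\bar w+\int\Gamma|w|^2$. Hence
\[
-2\re\langle Sw,\mathcal Yw\rangle=2\|\nabla w\|_2^2+2\int\Gamma|w|^2+N\re\langle P_\vf w,w\rangle+O(c_0)\|w\|_H^2 .
\]
The left-hand side is at most $\frac12\|Sw-2\mathcal Yw\|_2^2\le\|P_\vf w\|_2^2+C\|w\|_2^2$. For small $c_0$ and large $\mu$ we conclude that
\begin{equation}\label{A1}
\|w\|_H\le C\|P_\vf w\|_2 .
\end{equation}

\smallskip
\emph{Step 2: sources in $H^*$.}
Let $w\in H^1$ have compact support in $\BB_{2L}$. The operator $10\mu^2-P_\vf$ is coercive on $H^1_0(\BB_{3L})$. So there is $w_0$ in this space with $(P_\vf-10\mu^2)w_0=P_\vf w$ and $\|w_0\|_H\le C\|P_\vf w\|_{H^*}$. If $\chi\in C_0^\infty(\BB_{3L})$ equals $1$ on $\BB_{2L}$, then
\[
P_\vf(w-\chi w_0)=-10\mu^2\chi w_0-[P_\vf,\chi]w_0 .
\]
The right-hand side has $L^2$ norm at most $C\mu\|w_0\|_H$. In particular $w-\chi w_0\in H^2$, and \eqref{A1} gives
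\begin{equation}\label{A2}
\|w\|_H\le C\mu\|P_\vf w\|_{H^*} .
\end{equation}

\smallskip
\emph{Step 3: frozen coefficients.}
Let $\{\chi_j\}$ be a smooth partition of unity near $\overline{\BB_L}$, made of translates of one function by lattice points $x_j$. Let $\tilde\chi_j$ be translates of one cutoff, with $\tilde\chi_j=1$ near $\supp\chi_j$. Let $P_j$ be the constant coefficient operator with symbol
\[
p_j(\xi)=-G(x_j)\big(\xi+i\nabla\vf(x_j)\big)\cdot\big(\xi+i\nabla\vf(x_j)\big),
\]
and put
\[
\|w\|_{\pm,j}^2=\int(|p_j|+\mu)^{\pm1}|\hat w|^2d\xi .
\]
For $|\xi|\ge10\mu$ we have $|p_j|\ge c|\xi|^2$. Hence
\begin{equation}\label{A3}
\|w\|_H\le C\mu^{1/2}\|w\|_{+,j},\qquad\|f\|_{-,j}\le C\mu^{1/2}\|f\|_{H^*} .
\end{equation}
We claim that
\begin{equation}\label{A4}
\|w\|_{p^*}\le C\mu^{-\sigma}\|w\|_{+,j},\qquad\|f\|_{-,j}\le C\mu^{-\sigma}\|f\|_{p_*} .
\end{equation}
The second inequality is dual to the first. By a linear change of variables and scaling, the first reduces to
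\[
\|w\|_{p^*}\le C\big\||p|^{1/2}\hat w\big\|_2,\qquad p(\xi)=|\xi|^2-1+2i\xi_1 .
\]
Let $\mathbb S=\{\xi_1=0,\ |\xi|=1\}$. At distance at least $1/2$ from $\mathbb S$ we have $|p|\ge c(1+|\xi|^2)$, and Sobolev's inequality applies. Closer to $\mathbb S$ we have $|p|\ge c\operatorname{dist}(\xi,\mathbb S)$.

Suppose that $\hat w$ is supported within distance $d\le1/2$ of $\mathbb S$. For $N\ge3$, the Stein--Tomas theorem \cite[Chapter IX]{St} says that $f\mapsto\widehat{f\,d\sigma}$ is bounded from $L^2(S^{N-2})$ to $L^{2N/(N-2)}(\R^{N-1})$. Integrating over the radii, and using Bernstein's inequality in $x_1$, we get
\[
\|w\|_{\frac{2N}{N-2}}\le Cd^{\frac12+\frac1N}\|w\|_2 .
\]
For $N=2$ this holds, with the $L^\infty$ norm on the left, by the Cauchy--Schwarz inequality. Interpolation with $L^2$ gives $\|w\|_{p^*}\le Cd^{(N+2)/(2n)}\|w\|_2$. Since $(N+2)/(2n)>1/2$, we can sum over dyadic $d$, and \eqref{A4} follows.

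Split $w$ smoothly at frequency $10\mu$. The high frequency part has $H$ norm at most $C\|w\|_{+,j}$. To the low frequency part we apply H\"older's and Bernstein's inequalities and \eqref{A4}. This gives
\begin{equation}\label{A5}
\big\||\nabla w|+\mu|w|\big\|_{L^2(E)}\le C(1+\mu^N|E|)^{1/n}\|w\|_{+,j}.
\end{equation}

On $\supp\tilde\chi_j$ we have $|G-G(x_j)|\le C/\mu$ and $|\nabla\vf-\nabla\vf(x_j)|\le C$. Recall that
\[
\langle P_\vf w,\phi\rangle=-\int G(\nabla w-w\nabla\vf)\cdot(\nabla\bar\phi+\bar\phi\nabla\vf).
\]
It follows that, for $\chi=\chi_j$ or $\chi=\tilde\chi_j$,
\begin{equation}\label{A6}
\|P_\vf(\chi w)-\chi P_jw\|_{H^*}+\|P_j(\chi w)-\chi P_\vf w\|_{H^*}\le C\mu^{-1}\|w\|_{H(\supp\chi)} .
\end{equation}

\smallskip
\emph{Step 4: gluing.}
Let $w=e^\vf v$, $f=P_\vf w$, $f_j=\chi_jf$ and $I^2=\sum_j\|f_j\|_{-,j}^2$. By \eqref{A4}, and since $p_*\le2$,
\begin{equation}\label{A7}
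I\le C\mu^{-\sigma}\|f\|_{p_*} .
\end{equation}
Define $h_j$ by $\hat h_j=\bar p_j(|p_j|^2+\mu^2)^{-1}\hat f_j$. Then
\[
\|h_j\|_{+,j}\le C\|f_j\|_{-,j},\qquad\|P_jh_j-f_j\|_2\le C\mu^{1/2}\|f_j\|_{-,j} .
\]
Let $h=\sum_j\tilde\chi_jh_j$, which is supported in $\BB_{2L}$. We have
\[
P_\vf(h-w)=\sum_j\big(P_\vf(\tilde\chi_jh_j)-\tilde\chi_jP_jh_j\big)+\sum_j\tilde\chi_j(P_jh_j-f_j).
\]
The terms have supports of bounded diameter and bounded overlap. So \eqref{A3} and \eqref{A6} give $\|h\|_H\le C\mu^{1/2}I$ and $\|P_\vf(h-w)\|_{H^*}\le C\mu^{-1/2}I$. By \eqref{A2},
\[
\|w\|_H\le C\mu^{1/2}I .
\]
Using $|p_j|+\mu\le C|p_j|^2/(|p_j|+\mu)+C\mu$, and then \eqref{A3} and \eqref{A6} again, we obtain
\[
\sum_j\|\chi_jw\|_{+,j}^2\le C\sum_j\big(\|P_j(\chi_jw)\|_{-,j}^2+\mu\|\chi_jw\|_2^2\big)\le CI^2+C\mu^{-1}\|w\|_H^2\le CI^2 .
\]
Finally, apply \eqref{A4} and \eqref{A5} to each $\chi_jw$ and sum the squares, using $p^*\ge2$. Since $e^\vf\nabla v=\nabla w-w\nabla\vf$, the left-hand side of \eqref{carl1} is at most $CI$. Now \eqref{A7} completes the proof.
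\end{proof}

\end{document}
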